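\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Condition}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sT}{\mathbb{T}}
\newcommand{\weakc}{\stackrel{\mathrm{d}}{\longrightarrow}}
\DeclareMathOperator{\crit}{Crit}
\DeclareMathOperator{\spls}{spls}
\DeclareMathOperator{\cost}{cost}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:}}
\renewcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title[Optimal paths under strong disorder]{Optimal paths in strongly disordered random graphs: Universality and the scaling limit at the crossover}
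\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the edges of a random graph on $n$ vertices i.i.d.\ weights, and join vertices by paths of least total weight. Under weak disorder these paths have about $\log n$ edges. Under extreme disorder they follow the minimal spanning tree. Statistical physicists predicted in 2003--04 that the crossover occurs when the strength of the disorder is $\theta n^{1/3}$, that optimal paths then have about $n^{1/3}$ edges, and that their lengths obey a universal scaling law in $\theta$. We prove this in distribution, for the entire tree of optimal paths. For each $\theta\in(0,\infty]$ we construct a random compact real tree $\sT_\theta$, and we show that it is the scaling limit under three conditions on the near-critical structure of the graph. We verify the conditions for the complete graph, supercritical Erd\H{o}s--R\'enyi graphs, and the configuration model with exponential degree tails. Every $\sT_\theta$ has Minkowski dimension $3$. The family tends to the continuum minimal spanning tree as $\theta\to\infty$, and its typical height is asymptotic to $3\theta\log(1/\theta)$ as $\theta\to0$.
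\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Many questions about transport in networks concern the \emph{optimal path} between two vertices, the path of least total weight. For a fixed weight distribution, the optimal path in a mean-field random graph on $n$ vertices typically has order $\log n$ edges \cite{Janson,BHH}. The picture changes when the weights spread over many orders of magnitude, as $e^{sU}$ does for uniform $U$ and large $s$. From simulations and scaling arguments, Braunstein et al.\ \cite{BBCHS} and Sreenivasan et al.\ \cite{SKBBHS} (see also \cite{CLHS}) made the following predictions for networks whose degrees are not too heavy-tailed.
\begin{enumerate}
\item[(a)] Once the disorder strength $s$ is at least of order $n^{1/3}$, optimal paths have order $n^{1/3}$ edges.
\item[(b)] Their rescaled length follows a universal law that depends only on the ratio $\theta$ of $s$ to $n^{1/3}$. It stabilizes for large $\theta$, and is of order $\theta\log(1/\theta)$ for small $\theta$.
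\end{enumerate}

These predictions have motivated a substantial rigorous theory of critical percolation. The critical Erd\H{o}s--R\'enyi components, rescaled by $n^{-1/3}$, converge to random fractals $\crit_i(\lambda)$ \cite{Aldous,ABG}. Bhamidi, Broutin, Sen and Wang \cite{BBSW} proved that these limits are universal, and proposed their result as a starting point for objects that live on the supercritical giant component. For optimal paths themselves, the two sides of the crossover are understood on the complete graph. Formally setting $s=\infty$ gives the minimal spanning tree (MST), whose scaling limit was found in \cite{ABGM}. For $1\ll s\ll n^{1/3}$, Eckhoff, Goodman, van der Hofstad and Nardi \cite{EGHN} showed that the optimal path has about $s\log(n/s^3)$ edges. To our knowledge, no limit theorem was available for $s$ of order $n^{1/3}$ in any model.

This paper treats all disorder strengths from the crossover upwards. Let $\cT_n$ be the union of the optimal paths from a random root, with the metric that counts edges. For an explicit $\ell_n\asymp n^{1/3}$ we prove that
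\begin{equation}\label{eqn:main}
\ell_n^{-1}\cT_n\weakc\sT_\theta\qquad\text{whenever}\qquad s_n/\ell_n\to\theta\in(0,\infty].
\end{equation}
The random real tree $\sT_\theta$ depends neither on the graph model nor on the form of the weights.

For finite $\theta$, the optimal paths are not given by a greedy rule. Every edge of the critical window contributes comparably to the cost, and a route with one heavy edge may beat a route with several lighter ones. We show that this competition is confined to the critical window. Outside the window, a typical optimal path uses the same heavy edges as the MST. Inside it, the path is a geodesic for a Poissonian cost on $\crit_1(\lambda)$.

{\bf Organization of the paper:} Section \ref{sec:models} defines the models, and Section \ref{sec:prelim} the limit objects. The general theorem is in Section \ref{sec:res} and its applications are in Section \ref{sec:res-models}. Section \ref{sec:disc} discusses related work. The general theorem is proved in Section \ref{sec:pf-univ}, and the remaining results in Section \ref{sec:pf-models}.

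\subsection{Models}\label{sec:models}
Let $G=G_n$ be a random multigraph on $[n]=\{1,\dots,n\}$. Given $G$, its edges receive i.i.d.\ \emph{labels} $X_e$, uniform on $[0,b_n]$, where $\liminf b_n>1$. Labels are normalized so that the percolation threshold is at label $1$. Each model comes with a length scale $\ell=\ell_n\asymp n^{1/3}$. The \emph{weight} of $e$ is $Y_e=f(X_e)$, where $f=f_n$ is as follows.

\begin{ass}[Strong disorder]\label{ass:f}
The function $f_n$ is positive, strictly increasing and $C^1$ on $(0,b_n]$. There are numbers $s=s_n$ and a constant $c_0>0$ such that $s_n/\ell_n\to\theta\in(0,\infty]$,
\[
\lim_{(n,x)\to(\infty,1)}\frac{(\log f_n)'(x)}{s_n}=1,\qquad\text{and}\qquad x\,(\log f_n)'(x)\ge c_0s_n\ \text{ for }x\ge1 .
\]
\end{ass}

The standard examples are $f(x)=x^{s}$ and $f(x)=e^{sx}$. The cost of a path is its total weight, and $\gamma(u,v)$ is the a.s.\ unique path of least cost from $u$ to $v$. Let $V_n$ be the vertex set of the largest component of $G$. Let $u_0,u_1,\dots$ be independent uniform vertices of $V_n$, independent of the labels. The \emph{tree of optimal paths} is
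\[
\cT_n:=\bigcup_{v\in V_n}\gamma(u_0,v),
\]
rooted at $u_0$, with its graph distance and the uniform probability measure.

\subsubsection{Configuration model (CM)} The degrees $d_1,\dots,d_n$ are i.i.d.\ copies of a positive integer variable $d$ with a finite exponential moment. If their sum is odd, a largest degree is raised by one. The half-edges are paired uniformly. Put
\[
\mu=\E d,\qquad \nu=\E[d(d-1)]/\mu,\qquad\beta=\E[d(d-1)(d-2)],
\]
and assume $\nu>1$. We take $b_n=\nu$ and $\ell_n=\mu\nu\beta^{-2/3}n^{1/3}$. Random regular multigraphs of degree at least $3$ are included.

\subsubsection{Erd\H{o}s--R\'enyi and complete graphs (ER)} Here $b_n$ is arbitrary with $\liminf b_n>1$, and $\ell_n=n^{1/3}$. The graph has a Poisson$(nb_n/2)$ number of edges, with independent uniform endpoints. Deleting loops and keeping only the lightest of parallel edges changes no optimal path. It leaves the Erd\H{o}s--R\'enyi graph with edge probability $1-e^{-b_n/n}$. For $b_n=n^3$ it leaves, up to total variation $o(1)$, the complete graph $K_n$ with labels $nE_e$, where the $E_e$ are standard exponentials.

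\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Paths are self-avoiding. For a connected graph $K$, we write $|K|$ for its number of vertices and $\spls(K)$ for its number of surplus edges. Put $x(\lambda)=1+\lambda/\ell$. Let $G(\lambda)$ be the graph on $[n]$ formed by the edges with label at most $x(\lambda)$. Its components are \emph{clusters}, and $\cC(\lambda)$ is the largest one. We write $M$ for the minimal spanning forest of $G$, and $\pi[y,z]$ for the path between $y$ and $z$ in a path or forest $\pi$. Positive constants $c,C$ may change from line to line. ``Whp'' means with probability tending to $1$.

\subsection{GHP convergence}
We use the Gromov--Hausdorff--Prokhorov (GHP) distance between rooted compact metric measure spaces, which is complete and separable \cite{ADH}. We write $\ell^{-1}X$ for $X$ with distances divided by $\ell$. Let $\cN(X,\eta)$ be the least number of sets of diameter at most $\eta$ that cover $X$. Two elementary facts will be used.

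\smallskip\noindent{\bf (F1)} Suppose $\cN(X,\eta)\le J$, and sample $k$ independent points from a probability measure on $X$. Except with probability $(J/k)^{1/4}$, their empirical measure is within Prokhorov distance $\eta+(J/k)^{1/4}$ of that measure. (Compare the masses of the $J$ cells.)

\smallskip\noindent{\bf (F2)} In a complete separable metric space, suppose $Z_{n,k}\weakc Z^k$ for each $k$. Suppose also that, under suitable couplings, $\lim_k\limsup_n\pr(d(Z_n,Z_{n,k})>\eta)=0$ for all $\eta>0$. Then the laws of the $Z^k$ form a Cauchy sequence, and $Z^k$ and $Z_n$ converge in distribution to the same limit.

\subsection{Optimal paths on the continuum random graph}\label{sec:limit}
Let $\crit_1(\lambda)$ be the limit of the largest component of the Erd\H{o}s--R\'enyi graph with edge probability $n^{-1}+\lambda n^{-4/3}$, with distances divided by $n^{1/3}$ and measure normalized to mass one. We recall its a.s.\ properties from \cite{ABG,ABG2}. It is a compact geodesic space with finite surplus. Its measure is atomless and has full support. Let $\xi_0,\dots,\xi_k$, $k\ge1$, be independent samples from this measure, and let $\cR_k$ be the smallest connected subset containing them and all cycles. Then $\cR_k$ is a finite metric graph whose leaves are the $\xi_i$ and whose other vertices have degree $3$. The rest of $\crit_1(\lambda)$ consists of real trees, each attached at one point.

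Give each edge of $\cR_k$, of length $L$, an independent Poisson process of \emph{marks} on $(-\infty,\lambda]$ with intensity $L\,dy$. For $\theta<\infty$ the cost of the edge is
\begin{equation}\label{eqn:cost}
\sum_{\text{marks }y}e^{\theta y}.
\end{equation}
These costs are finite and independent, with atomless laws, so paths of least cost are unique. For $\theta=\infty$, paths of least cost are defined to be the paths in the MST of $\cR_k$, with edges ordered by their largest mark.

Let $\sT^k_{\theta,\lambda}$ be the union of the paths of least cost from $\xi_0$ to $\xi_1,\dots,\xi_k$. It carries its length metric, the root $\xi_0$, and the uniform measure on $\xi_1,\dots,\xi_k$.

\section{Results: Universality}\label{sec:res}

The first condition says that critical percolation on $G$ has the Erd\H{o}s--R\'enyi limit.

\begin{ass}[Critical window]\label{ass:window}
For each $\lambda$ there is a probability measure $m_\lambda$ on $\cC(\lambda)$, determined by the unlabelled graphs $G$ and $G(\lambda)$, such that $(\ell^{-1}\cC(\lambda),m_\lambda)\weakc\crit_1(\lambda)$ in the GHP sense. Further, $\spls(\cC(\lambda))\weakc\spls(\crit_1(\lambda))$.
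\end{ass}

The second concerns the graph above the window.

\begin{ass}[Supercritical regime]\label{ass:super}
There are $r>1$, $\delta\in(0,1/3)$ and $a,c,C,\lambda_0>0$ such that the following hold for large $n$.
\begin{enumerate}
\item[(a)] For $\lambda\in[\lambda_0,n^\delta]$, with probability at least $1-C\lambda^{-c}$, we have $\cC(\lambda)\subseteq\cC(r\lambda)$ and every path of $G(r^2\lambda)$ avoiding $\cC(\lambda)$ has at most $C\ell\lambda^{-a}$ edges.
\item[(b)] For $\lambda\in[\lambda_0,n^\delta]$, the expected number of edges on cycles of $G(\lambda)$ is at most $C\ell\lambda^C$.
\item[(c)] For any sequence $\lambda_n\in[n^\delta/r,n^\delta]$, the longest optimal path avoiding $\cC(\lambda_n)$ has $o_P(\ell)$ edges. So does the longest path of $M$ avoiding $\cC(\lambda_n)$.
\end{enumerate}
\end{ass}

The third says that the bulk of the vertices reaches $\cC(\lambda)$ at well-spread points. For a vertex $u$, let $u^\lambda$ be the first vertex of $\cC(\lambda)$ on the path of $M$ from $u$ to $\cC(\lambda)$. It is undefined if there is no such path.

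\begin{ass}[Entrance points]\label{ass:entrance}
Fix $k\ge1$ and $\lambda\ge\lambda_0$. Consider the joint law of $m_\lambda$, the labelled graph $\cC(\lambda)$, and $u_0^\lambda,\dots,u_k^\lambda$. Its total variation distance from the law in which these points are i.i.d.\ samples from $m_\lambda$ is at most $C_k\lambda^{-c}+o(1)$ as $n\to\infty$.
\end{ass}

\begin{thm}\label{thm:univ}
Under Conditions \ref{ass:f} and \ref{ass:window}--\ref{ass:entrance}, the limits in distribution
\[
\sT_{\theta,\lambda}:=\lim_{k\to\infty}\sT^k_{\theta,\lambda},\qquad\sT_\theta:=\lim_{\lambda\to\infty}\sT_{\theta,\lambda}
\]
exist in the rooted GHP topology, and $\ell_n^{-1}\cT_n\weakc\sT_\theta$. The limit is a compact real tree whose law depends only on $\theta$. The distance $H_\theta$ from its root to a point sampled from its measure is a.s.\ positive.
\end{thm}

\section{Results for the two random graph models}\label{sec:res-models}

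\begin{thm}\label{thm:models}
For CM and ER, and any weights satisfying Condition \ref{ass:f}, Conditions \ref{ass:window}--\ref{ass:entrance} hold. Hence \eqref{eqn:main} holds for these models.
\end{thm}

GHP convergence carries with it the height of a random point, which gives the following.

\begin{cor}\label{cor:hop}
Let $H_n$ be the number of edges of $\gamma(u_0,u_1)$. In the setting of Theorem \ref{thm:models}, $H_n/\ell_n\weakc H_\theta\in(0,\infty)$. In particular this holds
\begin{enumerate}
\item[(i)] on $K_n$ with weights $E_e^{s_n}$, if $s_n/n^{1/3}\to\theta$;
\item[(ii)] on CM with weights $e^{a_nU_e}$, $U_e$ uniform on $[0,1]$, if $a_n/(\nu\ell_n)\to\theta$.
\end{enumerate}
\end{cor}

The next theorem describes the family of limits.

\begin{thm}\label{thm:limit}
\begin{enumerate}
\item[(a)] The law of $\sT_\theta$ is continuous in $\theta\in(0,\infty]$. With its root forgotten, $\sT_\infty$ is the scaling limit of the MST of $K_n$ constructed in \cite{ABGM}.
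\item[(b)] As $\theta\to0$, $H_\theta/(3\theta\log(1/\theta))\to1$ in probability.
\item[(c)] For each $\theta\in(0,\infty]$, $\sT_\theta$ has Minkowski dimension $3$ a.s.
\end{enumerate}
\end{thm}

Corollary \ref{cor:hop} and Theorem \ref{thm:limit}(a),(b) are the two predictions of Section \ref{sec:intro}, in distributional form. They also show that the family $(\sT_\theta)$ contains a continuum of distinct laws.

\section{Discussion}\label{sec:disc}

\subsection{Minimal spanning trees}
The diameter of the MST of $K_n$ was determined in \cite{ABR} and its scaling limit in \cite{ABGM}. The same limit was obtained for random $3$-regular graphs in \cite{AS}, and heavy-tailed limits were constructed in \cite{BS}. When $s_n$ grows very fast, $\cT_n$ is the MST whp, so this case lies at the endpoint $\theta=\infty$. Our subject is the range in which the two trees differ.

We borrow two ideas from \cite{ABR,ABGM}. One is to control the graph along a geometric sequence of supercritical levels. The other is to approximate the whole tree by its part in $\cC(\lambda)$. We also use the fact that, given the MST and the labels outside it, its labels are independent and uniform below their replacement thresholds; compare \cite{LPS}.

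\subsection{The critical window}
The inputs in the window are \cite{Aldous,ABG,ABGM} for ER and \cite{BBSW,DHLS} for CM. The exploration estimates in Section \ref{sec:pf-models} follow the martingale method used, for example, in \cite{NP}. Theorem \ref{thm:limit}(b) is obtained by matching our result with \cite{EGHN}.

\subsection{What is not covered}
We prove convergence in distribution and do not address moments. For degrees with infinite third moment, \cite{BBCHS} predicts other exponents, which we do not treat. Erd\H{o}s--R\'enyi limits in the window are also known for inhomogeneous random graphs \cite{BBSW,BBBSW} and the hypercube \cite{BBN}. We have not verified our conditions for those models.

\section{Proofs: Universality}\label{sec:pf-univ}

Integrating the bounds in Condition \ref{ass:f} gives, for some $\delta_0>0$ and large $n$,
\begin{align}
\frac1x\int_0^xf(y)\,dy&\le\frac{Cf(x)}{s},&&1-\delta_0\le x\le b_n,\label{eqn:f1}\\
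f(x(\lambda'))&\ge e^{c(\lambda'-\lambda)}f(x(\lambda)),&&0\le\lambda\le\lambda'=o(\ell).\label{eqn:f2}
\end{align}
We also use $\ell/s\le C$. Note that given the unlabelled graphs $G$ and $G(\lambda)$, the labels in $G(\lambda)$ are i.i.d.\ uniform on $[0,x(\lambda)]$.

Suppose an optimal path $\gamma$ and another path $\pi$ have the same ends, and $e\in\gamma\setminus\pi$. Let $\gamma[y,y']$ be the subpath containing $e$ that meets $\pi$ only at $y$ and $y'$. We call $\gamma[y,y']\cup\pi[y,y']$ the \emph{detour cycle} of $e$. By optimality,
\begin{equation}\label{eqn:detour}
\cost(\gamma[y,y'])\le\cost(\pi[y,y']).
\end{equation}

\subsection{Optimal paths inside the critical window}
Fix $\lambda$, and let $\xi_0,\xi_1,\dots$ be i.i.d.\ samples from $m_\lambda$. Let $\cR^n_k$ be the smallest connected subgraph of $\cC(\lambda)$ containing $\xi_0,\dots,\xi_k$ and all cycles. Suppress its vertices of degree two and divide lengths by $\ell$.

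\begin{lem}\label{lem:reduced}
The combinatorial type and the edge lengths of $\cR^n_k$ converge jointly in distribution to those of $\cR_k$.
\end{lem}

\pf{Proof} GHP convergence implies Gromov--Hausdorff convergence of the spaces marked by the samples \cite[Proposition 10]{Miermont}. Pass to a subsequence along which this holds jointly with the convergence of $\spls(\cC(\lambda))$ to some limit $\sigma$. By Skorokhod's theorem, assume that the convergence is almost sure.

Subdivide $\cR_k$ into a simple graph in which each edge is the unique geodesic between its ends. Choose vertices of $\cC(\lambda)$ converging to the vertices of this graph, and join adjacent ones by graph geodesics. These geodesics converge to the corresponding edges. Thus two of them can meet only within rescaled distance $o(1)$ of a common end.

At each such end, take initial segments of length $o(1)$ that extend beyond all meeting points. Replace their union by a minimal subtree joining their two or three outer endpoints. This produces a subgraph of $\cC(\lambda)$ that has the type of $\cR_k$, and whose edge lengths converge to those of $\cR_k$.

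Hence $\sigma\ge\spls(\cR_k)$. The two sides have the same law by Condition \ref{ass:window}, so they are equal. The subgraph therefore contains every cycle of $\cC(\lambda)$ for large $n$, and it equals $\cR^n_k$.\qed

Let $\cT_n(\lambda)$ be the tree of optimal paths from $\xi_0$ in the graph $\cC(\lambda)$, with the measure $m_\lambda$.

\begin{prop}\label{prop:window}
The limit $\sT_{\theta,\lambda}$ exists, and $\ell^{-1}\cT_n(\lambda)\weakc\sT_{\theta,\lambda}$.
\end{prop}

\pf{Proof} Consider an edge of $\cR^n_k$ whose length tends to $L$. The points $\ell(X_e-1)$ along it converge to a Poisson process of intensity $L\,dy$ on $(-\infty,\lambda]$, independently for different edges.

Suppose $\theta<\infty$. Then $f(x(y))/f(1)\to e^{\theta y}$ locally uniformly. By \eqref{eqn:f1}, the labels below $x(-K)$ contribute at most $CLe^{-\theta K}+o(1)$ to the expected cost divided by $f(1)$. So the normalized costs converge to \eqref{eqn:cost}.

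Suppose $\theta=\infty$. By \eqref{eqn:f1}, the cost of an edge of $\cR_k^n$ is $1+o_P(1)$ times its largest weight. The ratio of the largest weights on two different edges tends to $0$ or $\infty$.

Every path between samples lies in $\cR_k^n$. In both cases, therefore, the subtree of $\ell^{-1}\cT_n(\lambda)$ spanned by $\xi_0,\dots,\xi_k$, with the empirical measure, converges to $\sT^k_{\theta,\lambda}$.

Next let $T$ be any spanning tree of a connected graph with surplus $\sigma$. We claim that a $\rho$-dense set $A$ of the graph is $((4\sigma+1)\rho+2\sigma)$-dense in $T$. A path of $T$ has at most $2\sigma(2\rho+1)$ vertices within $T$-distance $\rho$ of an endpoint of a non-tree edge. Walk along $T$ from any vertex towards $A$. Within that many steps we reach $A$, or we reach a vertex whose $\rho$-ball is the same in $T$ as in the graph. This proves the claim.

By Condition \ref{ass:window} and the full support of the limit measure, the samples become dense in $\ell^{-1}\cC(\lambda)$ as $k\to\infty$, in probability and uniformly in large $n$. The surplus is tight, so the same holds in $\ell^{-1}\cT_n(\lambda)$. Now (F1) and (F2) complete the proof.\qed

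\subsection{Paths that avoid the largest cluster}
For a cycle $Z$ of $G$, let $X_Z$ be its largest label. Let $\cE(\lambda)$ be the event that
\begin{equation}\label{eqn:cycle}
\sum_{e\in Z:\ X_e\le x(\lambda)}Y_e<\tfrac12f(X_Z)\qquad\text{for every cycle $Z$ with }X_Z>x(r\lambda).
\end{equation}

\begin{lem}\label{lem:cycle}
For $\lambda\in[\lambda_0,n^\delta]$, $\pr(\cE(\lambda)^c)\le Ce^{-c\lambda}$. On $\cE(\lambda)$, every optimal path between two vertices of $\cC(\lambda)$ lies in $G(r\lambda)$.
\end{lem}

\pf{Proof} Put $\lambda_j=r^j\lambda$, and consider the cycles with $x(\lambda_j)<X_Z\le x(\lambda_{j+1})$ for some $j\ge1$. If $\lambda_j-\lambda\ge\log^2n$, then \eqref{eqn:cycle} follows from \eqref{eqn:f2}, because a cycle has at most $n$ edges.

Otherwise $\lambda_{j+1}\le n^\delta$. Consider the edges that lie on cycles of $G(\lambda_{j+1})$ and have label at most $x(\lambda)$. By Condition \ref{ass:super}(b) and \eqref{eqn:f1}, their expected total weight is at most $C\lambda_j^Cf(x(\lambda))$. By \eqref{eqn:f2} and Markov's inequality, it reaches $f(x(\lambda_j))/2$ with probability at most $C\lambda_j^Ce^{-c(\lambda_j-\lambda)}$. Summing over $j$ gives the first claim.

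For the second, let $\pi$ be a path in $\cC(\lambda)$ with the same ends as the optimal path. Suppose the optimal path has an edge with label above $x(r\lambda)$. The heaviest edge of its detour cycle is not on $\pi$, so \eqref{eqn:cycle} contradicts \eqref{eqn:detour}.\qed

\begin{prop}\label{prop:short}
There is $C_1$ such that, with $h:=C_1\ell\lambda^{-a}$, the following holds for fixed $\lambda\ge\lambda_0$ with probability at least $1-C\lambda^{-c}-o(1)$. Every optimal path, path of $M$, or path of $G(r^2\lambda)$ that avoids $\cC(\lambda)$ has fewer than $h-1$ edges.
\end{prop}

\pf{Proof} Let $\lambda_j=r^j\lambda$ and $\cC_j=\cC(\lambda_j)$. Let $J$ be the last index with $\lambda_J\le n^\delta$. Except with probability $C\lambda^{-c}$, the events of Condition \ref{ass:super}(a) and the events $\cE(\lambda_j)$ hold for all $0\le j\le J$. This already covers paths of $G(r^2\lambda)$.

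Let $\gamma$ be an optimal path or a path of $M$ that avoids $\cC_0$. Let $I_j$ be the part of $\gamma$ between its first and last visits to $\cC_j$. Then $\emptyset=I_0\subseteq I_1\subseteq\dots\subseteq I_J$. Each $I_j$ lies in $G(\lambda_{j+1})$. For optimal paths this is Lemma \ref{lem:cycle}. For $M$ it holds because $M$ contains a spanning tree of every cluster.

Hence $I_j\setminus I_{j-1}$ consists of at most two paths of $G(r^2\lambda_{j-1})$ that avoid $\cC_{j-1}$. Also, $\gamma\setminus I_J$ consists of at most two paths to which Condition \ref{ass:super}(c) applies. So $\gamma$ has at most $\sum_{j<J}2(C\ell\lambda_j^{-a}+1)+o_P(\ell)$ edges, uniformly in $\gamma$.\qed

\subsection{Comparison with the minimal spanning tree}
Write $u_i'=u_i^{r\lambda}$, and let $\cT'$ be the tree of optimal paths from $u_0'$ in the graph $\cC(r\lambda)$.

\begin{prop}\label{prop:decomp}
Fix $k\ge1$ and $\lambda\ge\lambda_0$. With probability at least $1-C_k\lambda^{-c}-o(1)$, the following hold.
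\begin{enumerate}
\item[(i)] For all $z\in\cC(\lambda)$, $\gamma(u_0,z)$ is the concatenation of $\gamma(u_0,u_0')$ and $\cT'[u_0',z]$.
\item[(ii)] For $1\le i\le k$, $\gamma(u_0,u_i)$ is the concatenation of $\gamma(u_0,u'_0)$, $\cT'[u'_0,u'_i]$ and $\gamma(u'_i,u_i)$. The first and last pieces have at most $h$ edges.
\item[(iii)] The subtree $S$ of $\cT'$ spanned by $\cC(\lambda)$ and $u'_0,\dots,u'_k$ is also a subtree of $\cT_n$. In both trees, every vertex is within distance $2h$ of $S$.
\end{enumerate}
\end{prop}

\pf{Proof} For $e\in M$, let $x_e^*$ be the least label of an edge outside $M$ whose fundamental cycle contains $e$. Put $x_e^*=b_n$ if there is no such edge. A spanning forest is minimal exactly when $X_e<x_e^*$ for all its edges. Hence, given $G$, $M$ and the labels outside $M$, the labels $X_e$, $e\in M$, are independent and uniform on $[0,x_e^*]$.

If $e\in M$ lies on a cycle $Z$, then another edge of $Z$ crosses the cut that $e$ defines in $M$. So
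\begin{equation}\label{eqn:thresh}
X_e<x^*_e\le X_Z .
\end{equation}
In particular, the heaviest edge of a cycle is never in $M$.

Let $\Pi$ consist of the first $h$ and the last $h$ edges of each of the paths $M[u_0,u_i]$, $1\le i\le k$. This set is determined by $M$ and the $u_i$. By \eqref{eqn:f1},
\begin{equation}\label{eqn:key}
\E\sum_{e\in\Pi}\frac{Y_e}{f(x_e^*\vee1)}\le\frac{Ckh}{s}\le Ck\lambda^{-a}.
\end{equation}
We work on the event where this sum is less than $1/2$, where $\cE(\lambda)$, $\cC(\lambda)\subseteq\cC(r\lambda)$ and the conclusion of Proposition \ref{prop:short} hold, and where $u_0^\lambda,\dots,u_k^\lambda$ are defined and distinct. The last requirement has the stated probability by Condition \ref{ass:entrance}, since the limit of $m_\lambda$ is atomless.

On this event each $M[u_0,u_i]$ passes through $\cC(\lambda)$. Its two parts outside $\cC(\lambda)$ have at most $h$ edges each, so they lie in $\Pi$.

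Let $z$ be a vertex of $\cC(\lambda)$ or one of $u_1,\dots,u_k$. Put $\pi=M[u_0,z]$ and $\gamma=\gamma(u_0,z)$. Every edge of $\pi$ either belongs to $\Pi$ or has label at most $x(\lambda)$. Call an edge \emph{heavy} if its label exceeds $x(r\lambda)$.

Suppose $\gamma$ has a heavy edge outside $\pi$, with detour cycle $Z=\gamma[y,y']\cup\pi[y,y']$. The heaviest edge of $Z$ lies on $\gamma[y,y']$. By \eqref{eqn:thresh} and \eqref{eqn:cycle},
\[
\cost(\pi[y,y'])\le f(X_Z)\sum_{e\in\Pi}\frac{Y_e}{f(x_e^*\vee1)}+\sum_{e\in Z:\,X_e\le x(\lambda)}Y_e<f(X_Z)\le\cost(\gamma[y,y']).
\]
This contradicts \eqref{eqn:detour}. So all heavy edges of $\gamma$ lie on $\pi$.

Contract the clusters of $G(r\lambda)$. The heavy edges of $\pi$ become a simple path, and $\gamma$ travels from one end of this path to the other without repeating an edge. Thus $\gamma$ enters and leaves each of these clusters at the same vertices as $\pi$. Its part in $\cC(r\lambda)$ is optimal within that graph. This proves (i) and (ii), where the bounds on lengths come from Proposition \ref{prop:short}.

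It follows that $S\subseteq\cT_n$. In either tree, the path from a vertex towards the root reaches $\cC(\lambda)$ or the root within $h$ steps, by Proposition \ref{prop:short}. The root of $\cT_n$ is within distance $h$ of $u_0'$. This proves (iii).\qed

\subsection{Proof of Theorem \ref{thm:univ}}
Divide all distances by $\ell$. By Condition \ref{ass:entrance}, the law of $(\cT',m_{r\lambda})$ is within total variation distance $C\lambda^{-c}+o(1)$ of the law of $\cT_n(r\lambda)$. On the event of Proposition \ref{prop:decomp}, glue $\cT_n$ and $\cT'$ along $S$. In the resulting tree their Hausdorff distance is at most $2h/\ell$, and $u_i$ is within $h/\ell$ of $u_i'$ for $0\le i\le k$.

Fix $\eta>0$. First use this with $k=1$ and one large value of $\lambda$. Together with Proposition \ref{prop:window}, it gives $J$ such that
\[
\limsup_n\pr(\cN(\cT_n,\eta)>J)\le\eta .
\]
Now choose $k$ with $(J/k)^{1/4}\le\eta$, and let $\lambda$ be large again. On the event of Proposition \ref{prop:decomp}, $\cN(\cT_n,\eta)\le J$ implies $\cN(\cT',2\eta)\le J$.

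The points $u_1,\dots,u_k$ are i.i.d.\ samples from the measure of $\cT_n$. Up to total variation $C_k\lambda^{-c}+o(1)$, the points $u'_1,\dots,u'_k$ are i.i.d.\ samples from the measure of $\cT'$. The two empirical measures are within Prokhorov distance $h/\ell$ of each other. Applying (F1) in both trees gives
\[
\limsup_n\pr\big(d_{\mathrm{GHP}}(\cT_n,\cT')>C\eta\big)\le C\eta+C_k\lambda^{-c}.
\]
Let $\lambda\to\infty$ and then $\eta\to0$. Proposition \ref{prop:window} and (F2) show that $\sT_\theta$ exists and that $\cT_n\weakc\sT_\theta$. As a limit of finite trees with vanishing edge lengths, it is a real tree.

Finally, Proposition \ref{prop:decomp}(ii) bounds the length of $\gamma(u_0,u_1)$ below by the distance between $u'_0$ and $u'_1$ in $\cC(r\lambda)$. Two independent samples in $\crit_1(r\lambda)$ are at positive distance. So $\pr(H_\theta=0)\le C\lambda^{-c}$ for every large $\lambda$.\qed

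\section{Proofs: The two random graph models}\label{sec:pf-models}

We take $r=11/10$ and $\delta=3/10$, and let $\lambda_0$ be large. For $\lambda_0\le\lambda\le n^\delta$ put
\[
\eps=\lambda/\ell=O(n^{-1/30}),\qquad N=n\eps^3\asymp\lambda^3 .
\]

\subsection{Preliminaries}
Call a degree sequence \emph{typical} if $d_{\max}\le B\log n$ and
\[
\Big|n^{-1}\sum_vd_v^j-\E d^j\Big|\le n^{-2/5}\qquad\text{for }j\le4 .
\]
For large $B$, the degrees of CM are typical with probability $1-O(n^{-2})$.

For ER, fix $\nu\in(1,\liminf b_n)$. Given its degrees, the subgraph with labels at most $\nu$ is a configuration model with uniform labels on $[0,\nu]$. Given their sum, these degrees are multinomial. So they are typical for $d\sim\mathrm{Poisson}(\nu)$ with probability $1-O(n^{-2})$. For this law $\mu\nu\beta^{-2/3}=1$.

It is therefore enough to prove Lemmas \ref{lem:counts} and \ref{lem:dual} for a configuration model with a fixed typical degree sequence. By the Cauchy--Schwarz inequality, atypical sequences contribute $O(1)$ to the expectation in Condition \ref{ass:super}(b).

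An edge is \emph{open} if its label is at most the level under consideration, and \emph{closed} otherwise. We write $p$ for the probability of being open. It is bounded away from $1$.

To \emph{explore} from a vertex, declare it discovered and its unpaired half-edges active. In each step, an active half-edge is paired with a uniformly chosen other unpaired half-edge, and the label of the new edge is revealed. If the edge is open and leads to an undiscovered vertex, that vertex is discovered and its unpaired half-edges become active.

An open edge has \emph{two $t$-arms} if, after it is deleted, the open balls of radius $t$ around its two ends are disjoint, and each contains a vertex at distance exactly $t$ from its centre. Finally, put $D(K)=\sum_{v\in K}(1+d_v)$.

\subsection{Near-critical estimates}

\begin{lem}\label{lem:counts}
Consider a configuration model with degrees $d'_v\le d_v$ and $\Lambda':=\sum_vd'_v\ge cn$. Put $g=p\sum_vd'_v(d'_v-1)/\Lambda'$.
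\begin{enumerate}
\item[(a)] Suppose $g\le1+2\eps$, and let $t=\lceil1/\eps\rceil$. The expected number of edges that lie on an open cycle or have two $t$-arms is $O(n\eps^2)$. The expected number of triples of vertices at mutual open distance at most $t$ is $O(n\eps^{-3})$.
\item[(b)] Suppose $g\le1-\eps/2$, fix $\alpha\in(0,1/10]$, and let $t=\lceil N^\alpha/\eps\rceil$. With probability $1-O(N^{-\alpha})$, no open path has $6t$ edges, and the open components $K$ satisfy
\[
\sum_KD(K)^2\le\eps^2n^2N^{-1/2},\qquad\max_K|K|\le1+\eps^{-2}\log^4n .
\]
\end{enumerate}
\end{lem}

\pf{Proof} Put $\bar g=1+3\eps$ in (a) and $\bar g=1-\eps/4$ in (b). Let $J=\lfloor c_1\eps n\rfloor$ with $c_1$ small.

\emph{First moments.} Any $i\le3J$ disjoint pairs of half-edges all form open edges with probability at most $(p(1+\eps/8)/\Lambda')^i$. So in a count of open subgraphs of this size, each vertex of degree two contributes a factor at most $\bar g$. In particular, for $j\le J$:
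\begin{itemize}
\item the expected number of open paths with $j$ edges from $u$ to $v$ is at most $Cd_ud_v\bar g^j/n$;
\item the expected number of edges on open cycles of length $j$ is at most $\bar g^j$.
\end{itemize}
A triple as in (a) is joined by a possibly degenerate tripod with legs of length at most $t$. The expected number of these is at most $Cn(\sum_{j\le t}\bar g^j)^3=O(n\eps^{-3})$.

\emph{Arms.} Explore breadth-first, regarding active half-edges as individuals. During the first $2J$ steps, a step activates at least $i\ge1$ new half-edges with conditional probability at most
\[
p\sum_{v:\,d'_v>i}d'_v\big/(\Lambda'-4J-3).
\]
So the exploration is dominated by a branching process whose offspring variable $\zeta$ has mean at most $\bar g$ and satisfies $\pr(\zeta=0)\ge c$. We may enlarge $\zeta$ so that its mean equals $\bar g$, while keeping $\pr(\zeta=0)\ge c/2$.

Let $q_j$ be the probability that this process survives $j$ generations. Since $1-(1-q)^i\le iq-(i-1)^+q^2$, we have $q_{j+1}\le\bar gq_j-cq_j^2$. Hence $1/q_{j+1}\ge1/(\bar gq_j)+c$. This gives $q_j\le C\eps$ at $j=\lceil1/\eps\rceil-1$, and so $q_{t-1}\le C\eps\bar g^t$. The first $t$ generations have expected total size $O(1/\eps)$, so they contain $J$ individuals with probability $O(\eps/N)$.

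Now pair one half-edge, and explore from the two ends of the new edge in turn. Stop each exploration when it reaches generation $t-1$ or has made $J$ steps. If the edge has two $t$-arms, then neither exploration dies out. Summing over half-edges gives
\begin{equation}\label{eqn:arms}
\E\#\{\text{edges with two $t$-arms}\}\le Cn\eps^2\big(\bar g^t+N^{-1}\big)^2 .
\end{equation}

\emph{Part (a).} An edge on an open cycle either lies on one of length at most $2t+1$, or has two $t$-arms. The first kind has expected number $O(1/\eps)=O(n\eps^2)$. The second is bounded by \eqref{eqn:arms}.

\emph{Part (b).} An open path with $J$ edges exists with probability at most $Cn\bar g^J$, which is negligible. Off this event, the first moments bound the expected number of edges on cycles by $C/\eps$. They bound the expectation of $\sum_KD(K)^2$ by $Cn/\eps$. Markov's inequality gives the claim on $\sum_KD(K)^2$. With \eqref{eqn:arms}, it also shows that with probability $1-O(N^{-\alpha})$, fewer than $t$ edges lie on cycles and fewer than $t$ edges have two $t$-arms.

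Such a configuration has no open path with $6t$ edges, for the following reason.
\begin{equation}\label{eqn:bridges}
\parbox{0.85\textwidth}{An open path with $6t$ edges contains at least $t$ edges that lie on open cycles, or at least $t$ edges with two $t$-arms.}
\end{equation}
Indeed, if the first alternative fails, the path contains $5t$ bridges. All but the first $t$ and last $t$ of these have two $t$-arms.

It remains to bound $\max_K|K|$. Let $j=\eps^{-2}\log^4n$. If $j>J$, the bound follows from the one on $\sum_KD(K)^2$. Otherwise, the number of active half-edges has drift at most $-\eps/4$ and increments $O(\log n)$. By Azuma's inequality, an exploration lasts $j$ steps with probability at most $e^{-c\log^2n}$. Take a union bound over the starting vertex.\qed

For a set $S$ of vertices and a level $\lambda$, let $w(S)$ be the number of half-edges at $S$ not used by $G(\lambda)$ in CM. In ER let $w(S)=|S|$. In both cases $w(S)\le D(S)$.

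\begin{lem}\label{lem:dual}
Fix $\alpha\in(0,1/10]$. With probability $1-O(N^{-\alpha})$, we have $|\cC(\lambda)|\ge c\eps n$ and $w(\cC(\lambda))\ge c\eps n$, and the conclusions of Lemma \ref{lem:counts}(b) hold for the graph obtained from $G(r^2\lambda)$ by deleting the vertices of $\cC(\lambda)$.
\end{lem}

\pf{Proof} Explore with $p=(1+\eps)/\nu$. Whenever no half-edge is active, restart from an undiscovered vertex that has an unpaired half-edge. Put $\kappa=\beta/(\mu\nu)^2$ and $j^*=2\eps n/\kappa$, and run the exploration for $3j^*/2$ steps.

After $j$ steps there are $\Lambda_j=\Lambda-2j$ unpaired half-edges, where $\Lambda=\sum_vd_v$. Let $A_j$ be the number of active ones. Let $Q_j=\sum d'_v(d'_v-1)$, where the sum is over undiscovered vertices and $d'_v$ counts their unpaired half-edges. Write $A_j=S_j+R_j$, where $R_j$ counts the half-edges activated at starts and restarts. A restart happens only when $A_j=0$, so $R_j\le d_{\max}-\min_{i\le j}S_i$.

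The conditional mean of the next increment of $S$ is
\[
\frac{pQ_j}{\Lambda_j-1}-1-\frac{A_j-1}{\Lambda_j-1}.
\]
The next step decreases $Q$ by a conditional mean of
\[
\frac{p\sum (d'_v)^2(d'_v-1)+2(1-p)Q_j}{\Lambda_j-1}=\frac{\beta}{\mu\nu}+2\nu+o(1).
\]
The last equality is deterministic, because the sums change by $O(\eps n\log^3n)=o(n)$ during the whole exploration.

Fix a small $\eta>0$. The increments of $S$ have bounded conditional variance. By Doob's inequality, with probability $1-O(1/N)$ its martingale part stays within $\eta\eps^2n$ of zero. We work on this event.

Using only $d_{\max}=O(\log n)$, the drift of $S$ is $O(\eps\log^2n)$. So $|S_j|$, $R_j$ and $A_j$ are $O(\eps^2n\log^2n)$. Hence $A_j/\Lambda_j=o(\eps)$, and restarts change $Q$ by $o(\eps n)$ in total. Azuma's inequality for $Q$ now gives, uniformly in $j$ and outside an event of probability $o(1/n)$,
\begin{equation}\label{eqn:walk}
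\frac{pQ_j}{\Lambda_j}=1+\eps-\frac{\kappa j}n+o(\eps),\qquad\Big|S_j-\eps j\Big(1-\frac j{j^*}\Big)\Big|\le2\eta\eps^2n .
\end{equation}

Fix a small $\eta'>0$, and take $\eta$ much smaller. A cluster can be completed only when $S_j\le0$. By \eqref{eqn:walk}, none is completed during $[\eta'j^*,(1-\eta')j^*]$. One is completed during $[(1-\eta')j^*,(1+\eta')j^*]$, since otherwise $S+R$ would become negative. So a single cluster $K_0$ is explored in steps $(j_1,j_2]$, with $j_1\le\eta'j^*$ and $|j_2-j^*|\le\eta'j^*$.

Each step discovers a vertex with probability $p-o(1)$ and reveals a closed edge with probability $1-p$. By Azuma's inequality, $|K_0|\ge c\eps n$ and $w(K_0)\ge c\eps n$.

For $v\notin K_0$, let $d''_v$ be the number of half-edges of $v$ that are not paired with $K_0$. Then $\sum_v d''_v\ge\Lambda_{j_2}$. Also, $\sum_v d''_v(d''_v-1)$ exceeds $Q_{j_2}$ by at most the sum of $d_v^2$ over the vertices touched in the first $j_1$ steps. That sum is $O(\eta'\eps n)$, again by Azuma's inequality. So at level $r^2\lambda$, the degrees $d''$ have
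\[
g\le\frac{1+r^2\eps}{1+\eps}\big(1-\eps+O(\eta'\eps)\big)\le1-\eps/2 .
\]

Call a cluster $K$ of $G(\lambda)$ \emph{good} if $|K|,w(K)\ge c\eps n$ and the residual degrees outside $K$ satisfy the hypotheses of Lemma \ref{lem:counts}(b) at level $r^2\lambda$. We have shown that a good cluster exists with probability $1-O(1/N)$.

Being a good cluster is determined by the labelled edges touching $K$. Given these edges, the rest of the graph is a configuration model with i.i.d.\ labels. So the conclusions of Lemma \ref{lem:counts}(b) fail outside $K$ with conditional probability at most $\rho=O(N^{-\alpha})$. If they hold, all other clusters have at most $\eps nN^{-1/4}<c\eps n$ vertices. Then $K=\cC(\lambda)$, and no other cluster is good.

Let $\chi$ be the number of good clusters. The preceding paragraph gives $\E\chi\le1+\rho\,\E\chi$, so $\E\chi\le2$. Hence the conclusions fail outside some good cluster with probability at most $2\rho$.\qed

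On the event of Lemma \ref{lem:dual}, every cluster of $G(r\lambda)$ disjoint from $\cC(\lambda)$ is smaller than $\cC(\lambda)$. So $\cC(\lambda)\subseteq\cC(r\lambda)$. This proves Condition \ref{ass:super}(a), with $a=1-3\alpha$ for any $\alpha\in(0,1/10]$. Condition \ref{ass:super}(b) follows from Lemma \ref{lem:counts}(a).

\subsection{Exchangeability and its consequences}
Fix a level. Let $\cG$ be generated by the labelled open graph and, in CM, the degrees. Let $S$ be a $\cG$-measurable union of clusters. Write $G/S$ for the list of closed edges with their labels and ends, where an end in $S$ is recorded only as lying in $S$. The following is immediate from the definitions of the models.

\smallskip\noindent{\bf (E)} Given $\cG$ and $G/S$, the ends in $S$ are a uniform arrangement of the $w(S)$ unused half-edges of $S$ in CM. In ER they are independent uniform vertices of $S$.

\smallskip
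We use two systems of weights: the $Y_e$, and the \emph{rank weights} $2^{\mathrm{rank}(X_e)}$. For the rank weights, the paths of least cost are the paths of $M$. Let $d_*$ denote the least cost in the system under consideration. For $u\notin S$, the \emph{entrance edge} of $u$ into $S$ is the last edge of the cheapest path from $u$ to $S$. It is determined by $\cG$ and $G/S$.

\pf{Proof of Condition \ref{ass:super}(c)} Use either system of weights, and work at the level $\lambda^-=\lambda_n/r$. Put $\cC^-=\cC(\lambda^-)$. Here $\eps\asymp n^{-1/30}$, and the event of Lemma \ref{lem:dual} holds whp.

Fix a vertex $v$, and list the clusters in order of their $d_*$-distance from $v$. Given the first $j$ of them, let $S$ be the union of the others. The conditioning is determined by $\cG$ and $G/S$, and the next cluster contains the end of the entrance edge of $v$ into $S$. By (E), if $\cC^-$ has not yet appeared, it comes next with probability at least $c\eps$.

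So whp, for every $v$, at most $\eps^{-1}\log^2n$ clusters are reached before $\cC^-$. By Lemma \ref{lem:dual}, whp,
\begin{equation}\label{eqn:ball}
\#\{z:\ d_*(v,z)<d_*(v,\cC^-)\}\le n^{1/5}\qquad\text{for all }v .
\end{equation}
In particular, every component of $G$ that does not contain $\cC^-$ has at most $n^{1/5}$ vertices.

Now let $\gamma$ be a path of least cost from $u$ to $v$, in the component of $\cC^-$, that avoids $\cC(\lambda_n)\supseteq\cC^-$. Let $\Delta$ be the largest cost of a path in $\cC^-$. Every edge outside $G(\lambda_n)$ has weight greater than $\Delta$. This is clear for rank weights, and follows from \eqref{eqn:f2} for the $Y_e$. Further,
\[
\cost(\gamma)\le d_*(u,\cC^-)+\Delta+d_*(v,\cC^-).
\]
Remove from $\gamma$ the vertices counted in \eqref{eqn:ball} for $u$ and for $v$. What remains is a subpath of cost at most $\Delta$. It therefore lies in $G(\lambda_n)$ and avoids $\cC^-$. By Lemma \ref{lem:dual} it has at most $n^{1/5}$ vertices. So $\gamma$ has at most $3n^{1/5}$ vertices.\qed

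In CM, let $m_\lambda$ be the restriction of $w$ to $\cC(\lambda)$, normalized to mass one. In ER, let it be the uniform measure.

\pf{Proof of Condition \ref{ass:window}} For ER, $\cC(\lambda)$ has no loop or parallel edge whp, since its size is $O_P(n^{2/3})$. The GHP convergence is \cite[Theorem 4.1]{ABGM}, and the convergence of the surplus is \cite[Corollary 2]{Aldous}.

For CM, \cite[Theorem 4.7]{BBSW} gives the convergence of $\ell^{-1}\cC(\lambda)$ to $\crit_1(\lambda)$ with the uniform measure, and shows that $|\cC(\lambda)|$ is of exact order $n^{2/3}$ in probability. The convergence of the surplus is \cite[Theorem 3.6]{DHLS}. It remains to compare $m_\lambda$ with the uniform measure.

Fix an integer $L$. We claim that whp, every component $S$ of a graph obtained by deleting at most $L$ edges from $\cC(\lambda)$ satisfies
\begin{equation}\label{eqn:equi}
w(S)=(\nu-1)|S|+O(n^{3/5}).
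\end{equation}
To see this, fix a vertex and a set of at most $2L$ half-edges. Explore from the vertex, treating edges that contain one of these half-edges as closed. Call a step exceptional if it involves one of these half-edges or an already discovered partner. Among the first $n^{3/4}$ steps, the expected number of exceptional ones is $O(n^{1/2}\log n)$.

By Azuma's inequality, the following holds with probability at least $1-\exp(-n^{2/5})$, for all $j\le n^{3/4}$. The first $j$ steps include $O(n^{3/5})$ exceptional steps and $pj+O(n^{3/5})$ open labels. On this event, an exploration that ends at step $j\le n^{3/4}$ finds a set with
\[
|S|=pj+O(n^{3/5}),\qquad w(S)=(1-p)j+O(n^{3/5}).
\]
A longer exploration finds at least $cn^{3/4}$ vertices, which whp exceeds $|\cC(\lambda)|$. A union bound over the polynomially many choices proves \eqref{eqn:equi}.

Now take an $\eta\ell$-net of $\cC(\lambda)$, and partition $\cC(\lambda)$ into connected Voronoi cells. The number of cells is tight. The number of edges between different cells is at most the number of cells plus the surplus, so it is tight too. By \eqref{eqn:equi}, $m_\lambda$ and the uniform measure give each cell the same mass up to $o_P(1)$. Their rescaled Prokhorov distance is thus at most $2\eta+o_P(1)$.\qed

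\pf{Proof of Condition \ref{ass:entrance}} Use the rank weights, work at level $\lambda$, and put $\cC=\cC(\lambda)$. Let $V$ be the component of $G$ containing $\cC$. In both models $|V_n|\ge cn$ whp \cite{JL}. By Condition \ref{ass:super}(a) along the levels $r^j\lambda$, and by \eqref{eqn:ball}, we have $V=V_n$ with probability $1-O(\lambda^{-c})-o(1)$. So we may sample the $u_i$ from $V$, which is determined by $\cG$ and $G/\cC$.

Suppose that $u_0,\dots,u_k$ lie outside $\cC$ and have distinct entrance edges into $\cC$. By (E), the points $u_i^\lambda$ are then i.i.d.\ samples from $m_\lambda$, up to total variation $(k+1)^2/w(\cC)=o_P(1)$. Also $|\cC|=o_P(n)$. Since $|V|\ge cn$ whp, it remains to show the following. Two independent uniform vertices $u,v$ of $[n]$ share an entrance edge into $\cC$ with probability $O(\lambda^{-c})+o(1)$.

Suppose they share one. Then some cluster $K\neq\cC$ is strictly closer than $\cC$ to both $u$ and $v$, namely the cluster at the outer end of that edge. Among all such clusters, choose $K$ to minimize $d_*(u,K)+d_*(v,K)$.

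Each of $u,v$ either lies in $K$, or has its entrance edge into $K\cup\cC$ ending in $K$. If both lie outside $K$, then these two entrance edges are distinct. Otherwise, the cluster at the outer end of the common edge would contradict minimality.

Apply (E) with $S=K\cup\cC$ and sum over $K$. Given $\cG$, the probability of a shared entrance edge is at most
\[
\sum_{K\ne\cC}\Big(\frac{|K|}n+\frac{w(K)}{w(\cC)}\Big)^2 .
\]
On the event of Lemma \ref{lem:dual}, this is at most $CN^{-1/2}$.\qed

This completes the proof of Theorem \ref{thm:models}.

\subsection{Proof of Theorem \ref{thm:limit}}
We work on $K_n$ with weights $E_e^{s_n}$.

(a) Suppose $\theta_k\to\theta$. Choose $s^{(k)}_n$ with $s_n^{(k)}/n^{1/3}\to\theta_k$. Then choose $n_k$ increasing so fast that, at $n=n_k$, the law of $n^{-1/3}\cT_n$ is within $1/k$ of the law of $\sT_{\theta_k}$, and $s_n^{(k)}/n^{1/3}$ tends to $\theta$ along this sequence. Theorem \ref{thm:models}, applied along $n_k$, gives $\sT_{\theta_k}\weakc\sT_\theta$.

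For fixed $n$, as $s\to\infty$, the tree $\cT_n$ is eventually the MST a.s. So $\cT_n$ is the MST whp if $s_n$ grows fast enough. The rescaled MST converges by the main theorem of \cite{ABGM}, and this identifies $\sT_\infty$.

(b) The central limit theorem for the hopcount in \cite{EGHN} implies that
\[
\frac{H_n}{s_n\log(n/s_n^3)}\to1\quad\text{in probability,}\qquad\text{if }n^{1/4}\le s_n=o(n^{1/3}).
\]
Let $\theta_k\to0$. By Corollary \ref{cor:hop}, we can choose increasing $n_k$ with $s_{n_k}:=\theta_kn_k^{1/3}\ge n_k^{1/4}$ such that the laws of
\[
\frac{H_{n_k}}{s_{n_k}\log(n_k/s_{n_k}^3)}\qquad\text{and}\qquad\frac{H_{\theta_k}}{3\theta_k\log(1/\theta_k)}
\]
are within $1/k$ of each other. The claim follows.

(c) Fix $\alpha\in(0,1/10]$, so that $h=C_1\ell\lambda^{3\alpha-1}$. Put $\eps=r\lambda/\ell$ and $t=\lceil1/\eps\rceil$. Apply Proposition \ref{prop:decomp} with $k=1$, and Lemma \ref{lem:counts}(a) to $G(r\lambda)$. The tree $S$ lies in $G(r\lambda)$, contains $\cC(\lambda)$, and is $2h$-dense in $\cT_n$.

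By \eqref{eqn:bridges} and Markov's inequality, with probability $1-O(\lambda^{-\alpha})-o(1)$, the graph $G(r\lambda)$ has at most $\lambda^{3+\alpha}$ disjoint paths with $6t$ edges. A set of two or more points of $S$ at mutual distances greater than $12t$ yields as many such paths. Hence
\[
\cN(\cT_n,Ch)\le\lambda^{3+\alpha}.
\]

For the lower bound, suppose $\cN(\cT_n,t)=J$. Two vertices of $\cC(\lambda)$ at distance at most $t$ in $\cT_n$ are at distance at most $t$ in $G(r\lambda)$, because they are joined inside $S$. By convexity, $G(r\lambda)$ has at least $|\cC(\lambda)|^3/J^2$ triples at mutual distance at most $t$. By Lemmas \ref{lem:counts}(a) and \ref{lem:dual}, with probability $1-O(\lambda^{-c})-o(1)$,
\[
\frac{(c\eps n)^3}{J^2}\le n\eps^{-3}\lambda^{2\alpha},\qquad\text{that is,}\qquad J\ge c\lambda^{3-\alpha}.
\]

Now let $n\to\infty$. Covering numbers pass to Gromov--Hausdorff limits after changing the scale by a constant factor. So with probability $1-O(\lambda^{-c})$,
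\[
\cN(\sT_\theta,C\lambda^{3\alpha-1})\le\lambda^{3+\alpha}\qquad\text{and}\qquad\cN(\sT_\theta,c\lambda^{-1})\ge c\lambda^{3-\alpha}.
\]
By the Borel--Cantelli lemma along $\lambda=2^j$, the lower and upper Minkowski dimensions a.s.\ lie between $3-\alpha$ and $(3+\alpha)/(1-3\alpha)$. Let $\alpha\to0$.\qed

\end{document}
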